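\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Exact Closest Point is Only a Square Root Away}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a set of $n$ points in $\R^d$, for fixed $d$, where points and queries have polynomially bounded integer coordinates. For every $\sigma>0$, we give a randomized data structure for \emph{exact} nearest-neighbor queries with preprocessing time $n^{1+\sigma}$ and query time $n^{1-1/(1+\sqrt{d/(2\sigma)})}$, ignoring factors of $n^\eps$. The classical tradeoff saves only about $2(1+\sigma)/d$ in the exponent.

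We also solve halfspace emptiness in dimension $k(k+3)/2$ with preprocessing time $n^{2k/(k+1)}$ and query time $n^{(k-1)/(k+1)}$. These are exactly the exponents known for Hopcroft's problem in dimension $k$, which is a special case. As a consequence, bichromatic closest pair, diameter and Euclidean minimum spanning tree take $n^{2-(1-o_d(1))\sqrt{2/d}}$ time. For such inputs, this improves the exponent from 1991 for every $d\ge5$.
\end{abstract}

\section{Introduction}

In \emph{nearest-neighbor search}, one stores a set $P$ of $n$ points in $\R^d$ so that the point closest to a query can be found quickly. Throughout, $d$ is a constant and $\eps>0$ is an arbitrarily small constant.

\paragraph{Approximate search.}
Har-Peled, Raichel and Robson \cite{HRR} find a $(1+\xi)$-approximate nearest neighbor by a greedy walk in a graph with $O(n/\xi^d)$ edges. The walk takes $O(\xi^{-d}\log\Psi)$ time, where $\Psi$ is the spread of $P$. Lu and Tao \cite{LT} give related constructions and lower bounds, and Giliberti et al.\ \cite{GHSV} remove the spread. A query time of $\xi^{-d}$ stops beating a linear scan at $\xi\approx n^{-1/d}$. The authors of \cite{HRR} motivate approximation by the poor outlook for exact search, even in moderate dimensions. We revisit the exact problem.

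\paragraph{Exact search.}
The standard lifting turns ball emptiness in $\R^d$ into halfspace emptiness in $\R^{d+1}$. Clarkson \cite{Cla}, Matou\v{s}ek \cite{MatR}, and Agarwal and Matou\v{s}ek \cite{AM} obtain query time about $n/S^{1/\ceil{d/2}}$ with space $S$. The corresponding offline bound, for bichromatic closest pair and Euclidean minimum spanning tree (EMST), is $n^{2-2/(\ceil{d/2}+1)+\eps}$ \cite{AESW}. A recent preprint \cite{EMST3} announces near-linear time for EMST in three dimensions. We know of no published improvement of these exponents for $d\ge5$. Under SETH, the saving disappears once $d$ grows slowly with $n$, even for $O(\log n)$-bit coordinates \cite{Wil,Chen}.

\paragraph{Half the dimension, or its square root?}
The exponent $d/2$ comes from the number of faces of a convex polytope. The known obstacle is much smaller. \emph{Hopcroft's problem} asks whether any of $n$ points in $\R^k$ lies on any of $n$ hyperplanes, and its best published exponent is $2k/(k+1)$ \cite{Cha,CZ}. The condition $h(p)=0$ is the same as $h(p)^2\le0$, which is linear in the $k(k+3)/2$ nonconstant monomials of degree at most two in $p$. So Hopcroft's problem in dimension $k$ is a special case of halfspace emptiness in dimension $k(k+3)/2$. This squaring underlies the lower bounds of Erickson \cite{Eri} and Afshani \cite{Afs} in restricted models. It leaves a gap between an effective dimension of $d/2$ and one of $\sqrt{2d}$.

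\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|}
\hline
Exponent of $n$ & Known \cite{AESW,AM,MatR} & Theorem~\ref{thm:nn}\\
\hline\hline
One query, space $n^{1+\sigma}$ & $1-(1+\sigma)/\ceil{d/2}$ & $1-1/\bigl(1+\sqrt{d/(2\sigma)}\bigr)$\\
\hline\hline
Preprocessing and $n$ queries, $d=5,6$ & $3/2$ & $13/9$\\
\quad $d=7,8$ & $8/5$ & $3/2$\\
\quad $d=13$ & $7/4$ & $8/5$\\
\quad $d=19$ & $20/11$ & $5/3$\\
\quad large $d$ & $\approx2-4/d$ & $\approx2-\sqrt{2/d}$\\
\hline
\end{tabular}
\caption{Exact nearest-neighbor search in $\R^d$, up to $\eps$ in the exponent. The new bounds are for polynomially bounded integer coordinates.}
\label{tbl}
\end{table}

\subsection*{Our results}

We close this gap in favor of the square root, for integer inputs of absolute value at most $N=n^{O(1)}$. See Table~\ref{tbl}.
\begin{enumerate}[label=(\Roman*)]
\item \textsf{Matching Hopcroft's problem.} Halfspace emptiness in dimension $k(k+3)/2$ can be solved with preprocessing time $O(n^{2k/(k+1)+\eps})$ and query time $O(n^{(k-1)/(k+1)+\eps})$. This is classical for $k\le2$, and we prove it for all $k\ge3$. Lowering both exponents would lower the exponent of Hopcroft's problem for integer points in $\R^k$.

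\item \textsf{A new tradeoff for exact nearest neighbors.} For every $\sigma>0$, space $n^{1+\sigma+\eps}$ saves about $\sqrt{2\sigma/d}$ in the query exponent.
\end{enumerate}
For general $N$, the bounds are multiplied by $N^\eps$. We do not obtain them for real inputs of unbounded precision. The algorithms are Monte Carlo, and their constants come from a compactness argument, so we make no claim of practicality.

\paragraph{The idea.}
A query halfspace that contains a constant fraction of the points is easy. For the other queries, we look for a group of queries and a group of points that capture unusually many containments, and recurse on this pair. Suppose that no pair is good enough to achieve the exponents in (I). We reach a contradiction in two steps.

First, since the halfspaces are nearly empty, the points in a typical one lie close to a flat of codimension more than $k$. Second, we repeatedly pick such a point and project away from its tangent space. The large codimension keeps the incidences visible through about $k$ projections. The lack of a good pair forces the successive tangent spaces to have dimensions about $k,k-1,k-2,\dots$. Their sum is too large for the ambient space.

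Iterated tangential projection is classical in the study of secant varieties, going back to Terracini; see Zak \cite{Zak}. We combine it with polynomial partitioning \cite{GK}, and with the duality between rectangle inequalities and entropy inequalities \cite{CC}. The balancing in Section~\ref{sec:balance} is in the spirit of Blackwell approachability \cite{Bla}. A square root of the dimension also governs the rectangles in Lovett's bound for low-rank Boolean matrices \cite{Lov}, whose proof is different.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} has the definitions and the tools we cite. Section~\ref{sec:box} proves that a good pair exists. Section~\ref{sec:ds} builds the data structure. Two calculations are in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Systems and boxes}

We use homogeneous coordinates in $\R^D$, with $D\ge2$, and identify linear forms with vectors. Let $Q=[-1,1]^D$. A \emph{frame} is the image $\Gamma Q$ of $Q$ under an invertible linear map. Its \emph{size} is $|\det\Gamma|$.

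\begin{definition}
A \emph{system} consists of the following.
\begin{enumerate}[label=(\roman*),nosep]
\item Two standard Borel spaces $X,Y$ with nonatomic measures $\mu,\nu$ of total mass at most one. Each element carries a vector in $Q$, denoted by the same letter, and only finitely many vectors occur.
\item A bilinear form $f$. A pair $(x,y)$ is a \emph{conflict} if $f(x,y)<0$.
\item A probability measure $\pi$ on the conflicts.
\end{enumerate}
The system is \emph{$\delta$-sparse} if the conflicts have $(\mu\times\nu)$-measure at most $\delta$.
\end{definition}

Think of $X$ as the queries and $Y$ as the data. The measures are nonatomic only so that a point can be split into fractional copies.

\begin{definition}
For $s,t,v\in(0,1]$, an \emph{$(s,t,v)$-box} is a set $E\times F\subseteq X\times Y$ with $\mu(E)\le s$ and $\nu(F)\le t$, together with frames containing the vectors of $E$ and of $F$. The two sizes must be at most one, and their product at most $v$.
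\end{definition}

One can \emph{zoom} into a box of positive $\pi$-measure. Use the measures $\mu|_E/s$ and $\nu|_F/t$, condition $\pi$ on $E\times F$, and change coordinates on each side so that its frame becomes $Q$. The result is a $\delta/(st)$-sparse system. A box of the new system is a box of the old one, with the parameters multiplied.

\subsection{Admissible exponents}

For $0<A\le B$, let
\[
\Phi(A,B)=\Phi(B,A)=\frac{A(B+1)}2+\ceil B+3+\max\Bigl(0,\;B-\frac B{2A}\Bigr).
\]

\begin{definition}
A pair $(a,b)$ with $0<b<1<a$ is \emph{admissible} for $D$ if $\Phi(A,B)>D$ for all $A,B>0$ that satisfy
\begin{equation}\label{eq:line}
\frac bA+\frac{a-1}B<1-b.
\end{equation}
\end{definition}

These will be the preprocessing and query exponents. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:adm}
The following pairs are admissible.
\begin{enumerate}[label=(\Alph*),nosep]
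\item $\bigl(\frac{2k}{k+1},\frac{k-1}{k+1}\bigr)$, for an integer $k\ge3$ and $D\le\binom{k+2}2$.
\item $(13/9,\,4/9)$, for $D\le8$.
\item $\bigl(1+\sigma,\;1-1/(1+\sqrt{d/(2\sigma)})\bigr)$, for $\sigma>0$ and $D\le d+2$.
\end{enumerate}
\end{lemma}

\subsection{Background on partitioning}\label{sec:tools}

We use the following results, in fixed dimension $m$. A hyperplane \emph{crosses} a relatively open simplex if it meets the simplex without containing it.
\begin{enumerate}[label=(T\arabic*)]
\item \emph{Simplicial partitions} \cite{MatP}. A finitely supported probability measure in $\R^m$ can be split into parts of mass between $1/r$ and $2/r$, each contained in a relatively open simplex, so that every hyperplane crosses at most $c_1r^{1-1/m}$ of the simplices. Atoms may be split between parts.
\item \emph{Nets} \cite{HW}. With probability at least $1/2$, a random sample of size $O(\rho^{-1}\log\rho^{-1})$ meets every open halfspace of measure more than $\rho$.
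\item \emph{Cuttings} \cite{Cha}. For constant $\delta$ and any $n$ hyperplanes, a cube can be partitioned in $O(n)$ time into $O(1)$ relatively open simplices, each crossed by at most $\delta n$ of the hyperplanes.
\item \emph{Polynomial partitioning} \cite{GK}. Suppose a probability measure on $\R^m$ vanishes on every algebraic hypersurface. By repeated polynomial ham-sandwich cuts, there are $q$ polynomials of degree $O(2^{q/m})$ whose sign vector is uniform on $\{-,+\}^q$.
\item \emph{Sign patterns} \cite{BB}. On a real variety of dimension at most $e$, defined by polynomials of bounded degree, $q$ polynomials of degree at most $\Delta$ realize $O((q\Delta)^e)$ sign vectors.
\end{enumerate}

\subsection{Background on information}

We write $H$ for entropy and $I$ for mutual information, with natural logarithms. Let $W$ be a finite-valued random variable, jointly distributed with $(x,y)\sim\pi$. Its two \emph{costs} and its \emph{gain} are
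\[
\alpha=I(W;y\mid x),\qquad \beta=I(W;x\mid y),\qquad \gamma=I(W;y)-\alpha=I(W;x)-\beta .
\]
Thus $I(W;x,y)=\alpha+\beta+\gamma$. Fix $0<\lambda<\lambda_1<1$ and $0<\lambda'<\lambda_1'<1$ with $\lambda+\lambda'>1$, and set
\begin{equation}\label{eq:AB}
A=\frac{\lambda+\lambda'-1}{1-\lambda'},\qquad B=\frac{\lambda+\lambda'-1}{1-\lambda}.
\end{equation}

\begin{definition}
Let $\mu,\nu$ be measures of mass at most one, and let $\delta\ge0$. A law $\pi$ is \emph{$(K,\delta)$-diffuse} if its marginals are at most $K\mu$ and $K\nu$, and for all $E,F$,
\[
\pi(E\times F)\le K\max(\mu(E),\delta)^{\lambda_1}\max(\nu(F),\delta)^{\lambda_1'} .
\]
\end{definition}

Conditioning on an event of probability $c$ preserves this property, with $K/c$ in place of $K$.

\begin{lemma}\label{lem:entropy}
Suppose $\pi$ is $(K,\delta)$-diffuse, and $\delta\ge0$ is small enough in terms of $K$ and the number of values of $W$. Then
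\[
\gamma\le\alpha/A+\beta/B+O(1),
\]
where the constant depends only on $K$ and the four exponents.
\end{lemma}

\begin{proof}
Consider a value $w$ of probability $p_w>0$. Let $\pi_w$ be the conditional law of $(x,y)$, and let $\varphi,\chi\le K/p_w$ be the densities of its marginals with respect to $\mu,\nu$.

Suppose $p_w\ge K\delta$. Put $E_0=X$, and $E_i=\{\varphi>2^{i-1}\}$ for $i\ge1$. Then $\mu(E_i)\le2^{1-i}$, and $E_i$ is empty unless $2^{1-i}>\delta$. Also $\varphi^\lambda\le\sum_i2^{i\lambda}\mathbf 1_{E_i}$. Treating $\chi$ in the same way, we get
\[
\int\varphi^\lambda\chi^{\lambda'}d\pi\le K\sum_{i,j\ge0}2^{i\lambda+(1-i)\lambda_1}\,2^{j\lambda'+(1-j)\lambda_1'}=O(1).
\]
By Jensen's inequality,
\[
\lambda\int\ln\varphi\,d\pi_w+\lambda'\int\ln\chi\,d\pi_w\le \mathrm{KL}(\pi_w\|\pi)+O(1).
\]
If $p_w<K\delta$, the left side is at most $2\ln(K/p_w)$. For small $\delta$, these rare values contribute at most one to its average over $w$.

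The average of $\int\ln\varphi\,d\pi_w$ is $I(W;x)$ plus the divergence of the law of $x$ from $\mu$, and this divergence is nonnegative. The same holds for $\chi$. Hence $\lambda I(W;x)+\lambda'I(W;y)\le I(W;x,y)+O(1)$, which rearranges to the claim.
\end{proof}

\section{Heavy boxes via tangent spaces}\label{sec:box}

\subsection{Stubborn sequences}

Keep the exponents above, and fix $\theta>0$.

\begin{definition}
A sequence of systems, with laws $\pi_i$, is \emph{stubborn} if there are $K$ and $\delta_i\to0$ such that:
\begin{enumerate}[label=(\roman*),nosep]
\item The $i$th system is $\delta_i$-sparse, and $\pi_i$ is $(K,\delta_i)$-diffuse.
\item For every unit vector $z$ and every $s>0$, we have $\limsup_i\pi_i(|\ip zy|<s)\le Ks^\theta$. The same holds for $x$.
\end{enumerate}
\end{definition}

A stubborn sequence stays stubborn if we pass to a subsequence, or condition the $\pi_i$ on events whose probabilities are bounded away from zero.

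We prove that a stubborn sequence can exist only if $D\ge\Phi(A,B)$. The definition is symmetric in the two sides. In Sections~\ref{sec:flat} and~\ref{sec:tower} we therefore fix a stubborn sequence and assume $A\le B$.

\subsection{Conflicts lie near a flat of large codimension}\label{sec:flat}

The next lemma is the only place where sparsity is exploited.

\begin{lemma}\label{lem:radon}
Let $U_i\subseteq\R^D$ be subspaces of dimension at most $\ceil B+1$. There is $c>0$ with the following property. For every $\eta>0$ and all large $i$, one can assign to each $x$ a unit vector $z(x)\perp U_i$ so that
\[
\pi_i\bigl(|\ip{z(x)}y|\le\eta\bigr)\ge c .
\]
\end{lemma}

\begin{proof}
We drop the index $i$, and regard $x$ as the linear form $x(\cdot)=f(x,\cdot)$. Enlarging $U$ if necessary, let $\dim U=m+1$ with $1\le m<B+1$. We choose a large $r$, then a small $\omega$, and then a small $\rho$, all independent of $\eta$. After $\eta$ is given we choose a depth $\ell$, and finally let $i\to\infty$.

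\smallskip\noindent\emph{A tree on $X$.}
Choose $u\in U$ such that $x(u)=0$ only when $x|_U=0$. Condition $\pi$ on the most likely sign of $x(u)$. If this sign is nonzero, the forms $x|_U/|x(u)|$ lie in an affine space of dimension $m$. By (T1), every $C\subseteq X$ of positive probability can be split into at most $r$ \emph{children}, each of conditional probability at most $2/r$, with this property:
\begin{quote}
The restrictions $x|_U$ in the $j$th child lie in a polyhedral cone $\kappa_j$ with $O(1)$ constraints. Each $t\in U$ takes both strict signs on at most $c_1r^{1-1/m}$ of these cones.
\end{quote}
If the sign is zero, any split into equal parts has this property, with $\kappa_j=\{0\}$.

Let $G(y)$ be the cell containing $y$ in a grid with cells of diameter $\eta$. Partition $X$ into $O_{\eta,\rho}(1)$ classes, so that within a class the conditional laws of $G(y)$ given $x$ are within total variation distance $\rho$ of each other. Starting from these classes, split recursively to depth $\ell$. Let $W_h$ be the node of depth $h$ containing $x$.

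\smallskip\noindent\emph{Many children are hit.}
Since $W_\ell$ is a function of $x$, it has $\alpha=0$, $\beta=H(W_\ell\mid y)$ and $\gamma=H(W_\ell)-\beta$. Also $H(W_\ell)\ge\ell\ln(r/2)$. Lemma~\ref{lem:entropy} gives
\[
H(W_\ell\mid y)\ge\frac B{B+1}\,\ell\ln\frac r2-O(1).
\]
We have $H(W_0)=O_{\eta,\rho}(1)$. So for large $\ell$ there is a depth $h$ with
\begin{equation}\label{eq:level}
H(W_{h+1}\mid W_h,y)\ge\frac B{B+1}\ln r-2 .
\end{equation}
Write $C=W_h$, and let $\nu_C$ be the law of $y$ given $C$. The \emph{pattern} $\Pi=\Pi(C,y)$ is the set of children whose probability given $(C,y)$ is at least $1/r^2$. It is \emph{rich} if $|\Pi|>c_1r^{1-1/m}$.

The children outside $\Pi$ have total probability at most $1/r$. So when $\Pi$ is not rich, the child has conditional entropy at most $(1-1/m)\ln r+O(1)$. It always has entropy at most $\ln r$. Since $B/(B+1)>1-1/m$, Eq.~\eqref{eq:level} shows that for large $r$ the pattern is rich with probability at least $2c_0$. Here $c_0>0$ depends only on $B$.

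\smallskip\noindent\emph{Replacing $X$ by a bounded set.}
For each node $C$ of depth $h$, take a $\rho$-net $R_C$ for $\nu_C$. For its $j$th child, consider the cone of linear forms
\[
Z_j=\{v:\ v|_U\in\kappa_j,\ \text{and } v(y)\ge0\text{ for all }y\in R_C\}.
\]
It has a set of $O_\rho(1)$ generators. Each generator is negative on a set of $\nu_C$-measure at most $\rho$.

We can choose the nets so that $x$ lies in the cone of its own child with probability $1-o(1)$. Indeed, if $C$ has probability $p_C$, independent samples from its two marginals conflict with probability $O(\delta_i/p_C^2)$. The number of nodes is bounded, so this probability tends to zero on average over $C$. Now apply (T2) and a union bound over the sample.

If $x\in Z_j$, write it as a nonnegative combination of at most $D$ generators. Let $\mathcal N(x)\subseteq Y$ be the set where one of these generators is negative. Then $\nu_C(\mathcal N(x))\le D\rho$. For the remaining $x$, put $\mathcal N(x)=Y$.

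\smallskip\noindent\emph{Two nearby points with the same pattern.}
Draw $(C,y)$. Draw $y'$ from $\nu_C$, conditioned on having the same grid cell and pattern as $y$. The two are exchangeable. For each $j\in\Pi$, draw $x_j$ from $\pi$ conditioned on $y$ and on the $j$th child. Draw $x_j'$ in the same way, using $y'$. Say that the experiment \emph{fails} if $y'\in\mathcal N(x_j)$ or $y\in\mathcal N(x_j')$ for some $j$.

Let $x$ be drawn from $\pi$ given $(C,y)$. The sum of the laws of the $x_j$ is at most $r^2$ times the law of $x$. So the failure probability is at most $2r^2\Pr[y'\in\mathcal N(x)]$.

Let $y''$ be drawn from $\nu_C$ conditioned only on the cell $G(y)$. Except with probability $2^r\omega$, the pattern has probability at least $\omega$ given $C$ and $G(y)$. In that case the law of $y'$ is at most $1/\omega$ times the law of $y''$. By the choice of the initial classes, the law of $y''$ given $x$ is within $\rho$ of $\nu_C$. Therefore the failure probability is at most
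\[
2r^2\Bigl(2^r\omega+\frac{(D+1)\rho+o(1)}{\omega}\Bigr),
\]
which is below $c_0$ for suitable $\omega$ and $\rho$.

\smallskip\noindent\emph{The vector $z$.}
With probability at least $c_0$, the pattern is rich and the experiment does not fail. Since $x_j(y)<0$ and $x_j'(y')<0$, for each $j\in\Pi$ there are then generators $v_j,v_j'$ of $Z_j$ with
\[
v_j(y)<0\le v_j(y')\qquad\text{and}\qquad v_j'(y')<0\le v_j'(y).
\]
As $\Pi$ is rich, no $t\in U$ satisfies $v_j(t)>0>v_j'(t)$ for all $j\in\Pi$. By linear programming duality (Gordan's theorem), there are nonnegative coefficients, not all zero, such that
\[
z=\sum_{j\in\Pi}(s_jv_j-s_j'v_j')
\]
vanishes on $U$. We have $z(y)\le0\le z(y')$, and at least one inequality is strict. So $z\ne0$. After normalizing it, $|z(y)|\le\|y-y'\|\le\eta$.

We may take $z$ to depend only on $C$ and the selected generators. Thus each node has at most $M=O_{r,\rho}(1)$ possible vectors $z$, and $M$ does not depend on $\eta$. Assign the most successful one to all $x\in C$. Accounting for the initial conditioning, the lemma holds with $c=c_0/(3M)$.
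\end{proof}

\begin{lemma}\label{lem:limit}
There is a Borel law of pairs $(x,y)$, where $x$ is a tuple of $\ceil B+2$ orthonormal vectors in $\R^D$ and $y\in Q$, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item $y$ is almost surely orthogonal to all the vectors of $x$.
\item $y$ lies in any fixed proper linear subspace with probability zero.
\item The law is $(K,0)$-diffuse, for some $K,\mu,\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose we have orthonormal vectors $z_1(x),\dots,z_h(x)$, where $0\le h\le\ceil B+1$, whose inner products with $y$ are at most $o(1)$ in absolute value, $\pi_i$-almost surely. Condition on the event that this tuple is within $1/(10D)$ of a fixed orthonormal tuple, chosen so that the event has constant probability. Let $U_i$ be the span of the fixed tuple.

Apply Lemma~\ref{lem:radon}, with $\eta$ tending to zero slowly, and condition on the event it provides. The new vector is nearly orthogonal to the old ones. Gram--Schmidt therefore gives $z_{h+1}(x)$ using bounded coefficients, and its inner product with $y$ is $o(1)$. Continue until there are $\ceil B+2$ vectors.

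Replace each $x$ by its tuple, defined arbitrarily on discarded elements. The images of the three measures live on compact spaces, so they converge weakly along a subsequence. Property (i) is immediate. Property (ii) follows from the second condition of stubbornness.

For (iii), the domination of the marginals passes to the limit. For open $E,F$, weak convergence gives $\pi(E\times F)\le K\mu(\overline E)^{\lambda_1}\nu(\overline F)^{\lambda_1'}$. Shrinking neighborhoods gives the required bound for compact sets, and inner regularity gives it for Borel sets.
\end{proof}

\subsection{Counting dimensions}\label{sec:tower}

\paragraph{A field of random variables.}
Take the law of Lemma~\ref{lem:limit}. Draw $x$, and then draw $y_1,\dots,y_D$ independently given $x$. Among the real algebraic sets that contain $(x,y_1,\dots,y_D)$ with positive probability, let $\mathcal Z$ be minimal under inclusion. It exists by the descending chain condition, and it is irreducible. From now on, condition on $\mathcal Z$.

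Let $\F$ be the function field of $\mathcal Z$. By minimality, every nonzero element of $\F$ is a random variable that is almost surely defined and nonzero. Each pair $(x,y_j)$ is still diffuse with $\delta=0$. The coordinates of $y_j$, as elements of $\F$, are linearly independent over $\R$. Finally,
\begin{equation}\label{eq:indep}
I(y_j;\,y_1,\dots,y_{j-1}\mid x)=O(1),
\end{equation}
because the conditioned law has bounded divergence from a conditionally independent law.

\paragraph{Dimension as entropy.}
Consider a chain $\R=\F_0\subseteq\F_1\subseteq\cdots$ of finitely generated subfields of $\F$. Let $n_j=\td(\F_j/\R)$, and choose nested transcendence bases. For a large parameter $L$, apply (T4) to the basis of each $\F_j$, with $q=\ceil{n_jL/\ln2}$. Let $W_j$ collect the resulting sign vectors for $\F_1,\dots,\F_j$.

\begin{lemma}\label{lem:dim}
We have $H(W_j)=n_jL+o(L)$. For every finite tuple $\zeta$ of elements of $\F$,
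\[
H(W_j\mid\zeta)\le\td\bigl(\F_j(\zeta)/\R(\zeta)\bigr)\,L+o(L).
\]
\end{lemma}

\begin{proof}
The lower bound on $H(W_j)$ is (T4). Let $e$ be the transcendence degree in the display. By the theorem on the dimension of a generic fiber, for almost every value of $\zeta$ the basis of $\F_j$ lies on a variety of dimension at most $e$. The degrees of its equations do not depend on $L$ or on this value. The variable $W_j$ is the sign vector of $O(L)$ polynomials of degree $O(\exp L)$ in the basis. Now apply (T5). The empty tuple gives the upper bound on $H(W_j)$.
\end{proof}

Below, we divide all information quantities by $L$, and pass to a subsequence on which they converge. All error terms then vanish.

\begin{lemma}\label{lem:stubborn}
If a stubborn sequence exists, then $D\ge\Phi(A,B)$.
\end{lemma}

\begin{proof}
We construct fields $\F_j\subseteq\R(y_1,\dots,y_j)$, subspaces $S_j\subseteq\F^D$ defined over $\F_j$, and numbers $g_j\ge1$. Put $G_j=g_1+\dots+g_j$. Start with $\F_0=\R$ and $S_0=0$. Let $T$ be the space of linear forms spanned over $\F$ by the vectors of $x$, and let $T_j$ consist of those that vanish on $S_j$. We maintain
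\begin{equation}\label{eq:inv}
\dim T_j\ge\ceil B+2-G_j\qquad\text{and}\qquad I_j:=I(W_j;x)\le G_j .
\end{equation}
We perform step $j$ as long as $G_{j-1}<B+1$. In that case $T_{j-1}\ne0$. There are at most $\ceil B+1<D$ steps.

\smallskip\noindent\emph{Dependence on the earlier points.}
Let
\[
c_j=n_{j-1}-\td\bigl(\F_{j-1}(y_j)/\R(y_j)\bigr)\ge0 .
\]
Algebraically independent extensions of an algebraically closed field are linearly disjoint \cite[Ch.~VIII]{Lang}. This has the following consequence.
\begin{itemize}
\item[$(*)$] If the coordinates of $y_j$ are linearly dependent over the algebraic closure of $\F_{j-1}$, then $c_j\ge1$.
\end{itemize}
Indeed, if $c_j=0$ they would be dependent over $\mathbb C$, and hence over $\R$.

We claim that $y_j\notin S_{j-1}$. Otherwise $c_j\ge1$ by $(*)$, since $S_{j-1}$ is a proper subspace. Consider $W=W_{j-1}$ for the pair $(x,y_j)$. Eq.~\eqref{eq:indep} gives $\alpha=0$, and Lemma~\ref{lem:dim} gives $\gamma=I(W;y_j)\ge1$. So $\beta=I_{j-1}-\gamma<B$, which contradicts Lemma~\ref{lem:entropy}.

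\smallskip\noindent\emph{The projection.}
Choose coordinates on $\F^D/S_{j-1}$ that are defined over $\F_{j-1}$. Let $p$ be the image of $y_j$, scaled so that one coordinate equals one. Put $\F_j=\F_{j-1}(p)$ and
\[
a_j=\td(\F_j/\F_{j-1}),\qquad b_j=\td\bigl(\F_j(x)/\F_{j-1}(x)\bigr)\le a_j .
\]
The derivations $\partial\colon\F_j\to\F$ that vanish on $\F_{j-1}$ form a space of dimension $a_j$. The map $\partial\mapsto\partial p$ is injective, and $\partial p$ is zero in the normalized coordinate. So $p$ and the vectors $\partial p$ span a space of dimension $a_j+1$, defined over $\F_j$. This is the tangent space at $p$. Let $S_j$ be its preimage in $\F^D$.

The space $T_{j-1}$ has a basis defined over $\F_{j-1}(x)$, and each basis element $z$ satisfies $z(p)=0$. Differentiating, we get $z(\partial p)=0$ for every derivation of $\F_j(x)$ over $\F_{j-1}(x)$. So $T_{j-1}$ already vanishes on $b_j+1$ of the $a_j+1$ new dimensions. Hence
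\begin{equation}\label{eq:dims}
\dim S_j=\dim S_{j-1}+a_j+1,\qquad \dim T_j\ge\dim T_{j-1}-(a_j-b_j).
\end{equation}

Suppose $a_j=b_j$, so that $p$ and $x$ are algebraically independent over $\F_{j-1}$. A nonzero basis element of $T_{j-1}$ is a linear relation for $p$ over $\F_{j-1}(x)$. By linear disjointness, there is also a relation over the algebraic closure of $\F_{j-1}$. It pulls back to a relation for $y_j$, and $(*)$ applies. In all cases, then,
\begin{equation}\label{eq:one}
(a_j-b_j)+c_j\ge1 .
\end{equation}

\smallskip\noindent\emph{Costs and gain.}
Let $\alpha,\beta,\gamma$ refer to $W_j$ and the pair $(x,y_j)$. We have $\F_j\subseteq\F_{j-1}(y_j)$. By Lemma~\ref{lem:dim} and Eq.~\eqref{eq:indep},
\[
H(W_j\mid y_j)\le n_{j-1}-c_j,\qquad H(W_j\mid x,y_j)\ge H(W_{j-1}\mid x)=n_{j-1}-I_{j-1}.
\]
Since $H(W_j)=n_{j-1}+a_j$, it follows that
\[
I(W_j;y_j)\ge a_j+c_j,\qquad \beta\le I_{j-1},\qquad \alpha\le a_j-(I_j-I_{j-1}).
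\]
If $\zeta$ generates $\F_{j-1}$, then also
\[
\alpha\le I(\zeta;y_j\mid x)+H(W_j\mid x,\zeta)\le b_j .
\]
Define $g_j=\gamma$, so that $g_j\ge a_j+c_j-\alpha$. The two bounds on $\alpha$, with Eq.~\eqref{eq:one}, give
\[
g_j\ge I_j-I_{j-1},\qquad g_j\ge a_j-b_j,\qquad g_j\ge1 .
\]
Thus Eq.~\eqref{eq:inv} is maintained. Moreover, Lemma~\ref{lem:entropy} gives
\begin{equation}\label{eq:step}
b_j\ge\alpha\ge A\,(g_j-G_{j-1}/B).
\end{equation}

\smallskip\noindent\emph{Adding up.}
Let $J$ be the last step. Since $T_J$ vanishes on $S_J$, Eq.~\eqref{eq:dims} implies
\[
D\ge\dim S_J+\dim T_J\ge\ceil B+2+\sum_{j=1}^J(b_j+1).
\]
By Eq.~\eqref{eq:step} and the elementary Lemma~\ref{lem:sum}, the right side is at least $\Phi(A,B)$.
\end{proof}

\subsection{A balanced heavy box}\label{sec:balance}

Fix an admissible pair $(a_0,b_0)$ and small $\eps,\theta>0$. Put $a=a_0+\eps$, $b=b_0+\eps$ and $\tau=a-b$. We no longer assume $A\le B$.

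\begin{lemma}\label{lem:move}
There is $\delta_0>0$ with the following property. For every $\delta_0$-sparse system, and all $l,l'\ge0$ with $\tau l+l'=a$, there is an $(s,t,v)$-box with $s,t,v\ge\delta_0$ and
\[
\pi(E\times F)\ge3\,s^{l}t^{l'}v^\theta .
\]
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\delta_i\to0$ whose weights converge to some $(l,l')$.

Suppose $l>1$. Split $X$ into $\ceil{1/s}$ sets of measure at most $s$. Adding their inequalities and letting $i\to\infty$ gives $1\le3\ceil{1/s}s^l$, which is false for small $s$. So $l\le1$, and likewise $l'\le1$. These bounds force $l,l'>0$.

Choose positive $\lambda<\lambda_1<l$ and $\lambda'<\lambda_1'<l'$ with $\tau\lambda+\lambda'>a_0$. The last inequality can be written as
\[
b_0(1-\lambda')+(a_0-1)(1-\lambda)<(1-b_0)(\lambda+\lambda'-1).
\]
So $\lambda+\lambda'>1$, and the numbers in Eq.~\eqref{eq:AB} satisfy Eq.~\eqref{eq:line} for $(a_0,b_0)$. Hence $\Phi(A,B)>D$.

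We now extract a stubborn sequence. Boxes with $v=1$ give the rectangle bound in the definition of diffuseness, for large $i$. For a unit vector $z$, the part of $Q$ with $|\ip z\cdot|<s$ lies in a frame of size at most $\sqrt D\,s$. This gives the second condition of stubbornness.

It remains to bound the marginals. The set where the first marginal has density more than $C$ with respect to $\mu$, including its singular part, has $\mu$-measure at most $1/C$. Its probability is therefore at most $3C^{-\lambda_1}\le1/4$, for a large constant $C$. The same holds for $Y$. Condition on avoiding both sets. The resulting sequence is stubborn, contradicting Lemma~\ref{lem:stubborn}.
\end{proof}

The box of Lemma~\ref{lem:move} may shrink only one side. We restore the balance by putting more weight on the side that lags.

\begin{lemma}\label{lem:balanced}
For every $K$ there is $\delta>0$ such that every $\delta$-sparse system has an $(s^\tau,s,v)$-box with $s,v\ge\delta$ and
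\[
\pi(E\times F)\ge Ks^av^\theta .
\]
\end{lemma}

\begin{proof}
For a small $\eta>0$, let
\[
\psi(u,w)=-\frac a\eta\ln\bigl(e^{-\eta u/\tau}+e^{-\eta w}\bigr)\le a\min(u/\tau,w).
\]
Its gradient $(l,l')$ is nonnegative and satisfies $\tau l+l'=a$. Its second derivatives are $O(\eta)$.

Maintain an $(e^{-u},e^{-w},v)$-box, initially the whole system, and let $p=\ln\bigl(v^\theta/\pi(E\times F)\bigr)$. In each round, zoom into the current box and apply Lemma~\ref{lem:move} with $(l,l')=\nabla\psi(u,w)$. The increments satisfy
\[
0\le\Delta u,\Delta w\le\ln(1/\delta_0),\qquad \Delta p\le l\,\Delta u+l'\Delta w-1 .
\]
For small $\eta$, Taylor's theorem gives $\Delta\psi\ge l\,\Delta u+l'\Delta w-1/2$. So $p-\psi$ drops by at least $1/2$ in each round. After a constant number $R$ of rounds,
\[
p\le a\min(u/\tau,w)-\ln K .
\]
Take $s=\exp(-\min(u/\tau,w))$. With $\delta=\delta_0^{2R+1}$, all the intermediate systems are $\delta_0$-sparse, and $s,v\ge\delta$.
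\end{proof}

\section{Exact search via heavy boxes}\label{sec:ds}

Consider halfspace emptiness in $\R^d$, and let $D=d+1$. The coordinates of the points and the coefficients of the queries are integers of absolute value at most $N$. We keep $a,b,\tau$ from Section~\ref{sec:balance}. Let $K$ be a large constant, and take $\delta$ from Lemma~\ref{lem:balanced}.

\subsection{The construction}

\paragraph{Perturbation.}
An integer point $p$ satisfies $\ip hp+h_0\le0$ exactly when $\ip{(2h,2h_0-1)}{(p,1)}<0$. The latter inner product is odd, and hence nonzero. So we look for a conflict between integer vectors in $\R^D$.

Let $G=(nN)^{\ceil a+D+3}$. Multiply each data or query vector by a large constant times $GN$, and add an independent uniform vector from $\{1,\dots,G\}^D$. This changes no conflict. By the Schwartz--Zippel lemma, with probability $1-o(1)$ every $D$ data vectors are linearly independent, and we assume this below. All vectors lie in a cube of side $(nN)^{O(1)}$. Let $V_0$ be the square of its size as a frame, and choose the constant $\theta$ so that $V_0^\theta=O((nN)^\eps)$.

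\paragraph{Nodes.}
The structure is a tree. A node holds $m$ data vectors, a \emph{data frame} containing them, and a \emph{query frame} containing all queries that reach it. Let $V$ be the product of the sizes of the two frames. The root has $m=n$ and $V=V_0$.

A node is a \emph{leaf} if $m\le m_0$, for a large constant $m_0$. Otherwise, it is \emph{dead} if its query frame has size less than $1/D!$, and \emph{internal} if not. The integer vectors in a frame of size less than $1/D!$ lie in a proper subspace, because their determinants are integers of absolute value less than one. In particular, an internal node has $V\ge1/D!^2$.

At an internal node, change coordinates so that both frames are $Q$. Each data vector defines a hyperplane in the query cube. Compute a cutting by (T3), and refine it so that its simplices have diameter at most $\delta$. A simplex is \emph{shallow} if at most $\delta m$ data vectors conflict with one or more of its vertices. In any other simplex, one such data vector has a hyperplane that does not cross the simplex. This vector conflicts with every query in the simplex, and we store it as a \emph{witness}.

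Let $X_0$ be the set of vertices of the shallow simplices. Two data vectors have the same \emph{type} if they conflict with the same members of $X_0$ and lie in the same cell of a grid with cells of diameter $\delta$. Let $Y_0$ contain one representative of each type, and let $\nu$ give the frequencies of the types. Both $X_0$ and $Y_0$ have constant size.

\paragraph{Tiles.}
A \emph{tile} consists of a set $E\subseteq X_0$, a function $\varphi\colon Y_0\to[0,1]$, and numbers $s,v\in[\delta,1]$. We require $\sum_y\nu(y)\varphi(y)\le s$. We also require that $E$ and the support of $\varphi$ lie in frames of size at most one whose sizes multiply to at most $v$.

In the rest of this section, the constants in $O(1/K)$ and $O(v)$ do not depend on $K$ or $\delta$.

\begin{lemma}\label{lem:cover}
In constant time, one can compute $O(1)$ tiles, each with $s^av^\theta=O(1/K)$, and weights $w\ge0$ on them, such that:
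\begin{enumerate}[label=(\Alph*),nosep]
\item $\sum w\,\mathbf 1_E(x)\varphi(y)\ge1$ for every conflict $(x,y)\in X_0\times Y_0$.
\item $\sum w\,s^av^\theta=O(1/K)$.
\item $\sum w\,\mathbf 1_E(x)s^bv^\theta=O(1/K)$ for every $x\in X_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If there are no conflicts, use no tiles. Otherwise, let $\mu$ be any distribution on $X_0$, and $\pi$ any distribution on the conflicts. Replace each element by a unit interval of copies. This gives a system, which is $\delta$-sparse because every $x\in X_0$ conflicts with $\nu$-measure at most $\delta$.

Take the box of Lemma~\ref{lem:balanced}. Let $\chi(x)$ and $\varphi(y)$ be the fractions of the copies that it contains, and let $E=\{\chi>u\}$ for a uniform $u\in[0,1]$. The expectation of $\mu(E)$ is at most $s^{a-b}$. So some outcome satisfies
\begin{equation}\label{eq:dual}
\sum_{x,y}\pi(x,y)\mathbf 1_E(x)\varphi(y)\ge\frac K2\,v^\theta\bigl(s^a+s^b\mu(E)\bigr).
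\end{equation}
In particular, $s^av^\theta\le2/K$. Round $\varphi$ up to multiples of $\delta$, double $s$, and round $s,v$ up to powers of two, capping everything at one. This loses only a constant factor in Eq.~\eqref{eq:dual}, and leaves a constant number of possible tiles.

Over these tiles, minimize $\max_x\sum w\,v^\theta(s^a+s^b\mathbf 1_E(x))$ subject to (A). This is a linear program of constant size. Its dual variables are a distribution $\mu$ and a multiple of a distribution $\pi$. By Eq.~\eqref{eq:dual}, that multiple, and hence the optimum, is $O(1/K)$.
\end{proof}

\paragraph{Children.}
For each tile, create a Poisson number of independent children, with mean $2w$. From a type $y$ with $m_y$ members, a child receives a uniformly random subset of $\ceil{\varphi(y)m_y}$ members. For large $m_0$, the child has at most $2sm$ vectors.

The two frames of the child are chosen to contain the $\delta$-neighborhoods of $E$ and of the support of $\varphi$. To bound their sizes, intersect a frame of size $v_1\le1$ with $Q$. The $\delta$-neighborhood of this intersection is a symmetric convex body of volume $O(v_1+\delta)$. By John's theorem it lies in a frame of size $O(v_1+\delta)$. Since $\delta\le v$, the child has $V_{\rm child}=O(v)\,V$. These frames can be taken from a fixed finite list of rational matrices.

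\paragraph{Answering queries.}
Start at the root. At a leaf, test all the vectors. At a dead node, do nothing. At an internal node, locate the simplex containing the query. If it has a witness, return the witness. Otherwise, recurse into every child whose set $E$ contains a vertex of this simplex.

\subsection{Analysis}

\begin{lemma}\label{lem:time}
The expected preprocessing time is $O(n^aV_0^\theta)$. The expected time of any fixed query is $O(n^bV_0^\theta)$.
\end{lemma}

\begin{proof}
Give a node the potential $m^aV^\theta$. For large $K$, each child has at most half the potential of its parent. So the depth is $O(\log(nN))$, and all numbers have $O(\log(nN))$ bits. By Lemma~\ref{lem:cover}(B), the expected total potential of the children is also at most half that of the parent. Thus the expected sum over all nodes is at most $2n^aV_0^\theta$. An internal node has $O(1)$ children in expectation and takes $O(m)$ expected time. Since $V=\Omega(1)$, this is within a constant factor of its potential.

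For a query, use the potential $m^bV^\theta$. A simplex has at most $D+1$ vertices. By Lemma~\ref{lem:cover}(C), the visited children have expected total potential at most half that of the parent. Each internal node has potential $\Omega(1)$, and the bound follows.
\end{proof}

\begin{lemma}\label{lem:correct}
If a query has a conflict, the search finds one with probability at least $1/2-o(1)$.
\end{lemma}

\begin{proof}
Fix a perturbed query and a data vector $p$ in conflict with it. Consider a visited node that contains $p$. We claim that, with probability at least $1/2$, the search from this node finds a conflict or reaches a dead node.

We use induction on the potential. The claim is clear at leaves, at dead nodes, and for simplices with a witness. Otherwise, by linearity, $p$ conflicts with a vertex of the shallow simplex containing the query. By Lemma~\ref{lem:cover}(A), the number of visited children that contain $p$ is Poisson with mean at least two. Their subtrees are built independently. So the success probability is at least $1-e^{-1}\ge1/2$.

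The integer queries that reach a given dead node lie in a proper subspace. The perturbation of the query is independent of the tree, so the query reaches that node with probability at most $1/G$. The expected number of nodes is $O(n^aV_0^\theta)=o(G)$, which completes the proof.
\end{proof}

Build $O(\log(nN))$ independent copies, and abort a construction or a search when it exceeds $100$ times its bound in Lemma~\ref{lem:time}. After rescaling $\eps$, we get the following.

\begin{theorem}\label{thm:half}
Let $(a,b)$ be admissible for $D=d+1$, and let $\eps>0$. A set of $n$ points in $\{-N,\dots,N\}^d$ can be preprocessed in $O(n^{a+\eps}N^\eps)$ time and space for the following query. Given a halfspace with integer coefficients of absolute value at most $N$, return a point in it or report that it is empty. A query takes $O(n^{b+\eps}N^\eps)$ time. Its answer is correct with probability at least $1-(nN)^{-c}$, for any desired constant $c$.

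In particular, for $k\ge3$ and $d\le k(k+3)/2$, one can take $a=2k/(k+1)$ and $b=(k-1)/(k+1)$.
\end{theorem}

\begin{theorem}\label{thm:nn}
Let $P$ be a set of $n$ points in $\R^d$, where points and queries have integer coordinates bounded by $n^{O(1)}$. Exact nearest-neighbor and farthest-neighbor queries can be answered, with high probability, in $O(n^{b+\eps})$ time after $O(n^{a+\eps})$ preprocessing, for each of the following choices.
\begin{enumerate}[label=(\Alph*),nosep]
\item $a=2k/(k+1)$ and $b=(k-1)/(k+1)$, for any integer $k\ge3$ with $d+2\le\binom{k+2}2$.
\item $a=13/9$ and $b=4/9$, if $d\le6$.
\item $a=1+\sigma$ and $b=1-1/\bigl(1+\sqrt{d/(2\sigma)}\bigr)$, for any $\sigma>0$.
\end{enumerate}
In cases (A) and (B), bichromatic closest pair, diameter and EMST can be computed in $O(n^{a+\eps})$ time, with high probability.
\end{theorem}

\begin{proof}
Lift $p$ to $(p,\|p\|^2)$. Balls and their complements become halfspaces in $\R^{d+1}$, so $D=d+2$. Apply Theorem~\ref{thm:half} and Lemma~\ref{lem:adm}, and binary search over the integer squared radius. As long as the answers are correct, the sequence of queries is fixed, so a union bound applies.

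In cases (A) and (B) we have $a=1+b$, and $n$ queries solve bichromatic closest pair and diameter. The reduction of Agarwal et al.\ \cite{AESW} computes the EMST from bichromatic closest pairs of subsets of the input, with polylogarithmic overhead.
\end{proof}

\begin{remark}
For real points of spread $\Psi$, the same exponents hold for $(1+\xi)$-approximate nearest neighbors, with an extra factor of only $(\Psi/\xi)^\eps$. Scale so that the closest pair is at distance one. Any answer is valid for a query farther than $\Psi/\xi$ from $P$. Round the points and the other queries to a grid of side $\xi/(20\sqrt d)$, so that $N=O(\Psi/\xi^2)$. Every distance changes by at most $\xi/10$. If the nearest neighbor is within distance $1/4$, it is still the nearest after rounding. Otherwise the relative error is at most $\xi$.
\end{remark}

\appendix
\section{Two calculations}

\begin{lemma}\label{lem:sum}
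Let $g_1,\dots,g_J\ge1$ have partial sums $G_j$, with $G_J\ge B+1$. If $b_j\ge\max\bigl(0,A(g_j-G_{j-1}/B)\bigr)$ for all $j$, then
\[
\sum_{j=1}^J(b_j+1)\ge\frac{A(B+1)}2+1+\max\Bigl(0,\;B-\frac B{2A}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $J'$ be the first index with $G_{J'}\ge B$. If $G_{J'}>B+1$, decrease $g_{J'}$ until $G_{J'}=B+1$. It remains at least one, and the bounds on $b_1,\dots,b_{J'}$ still hold.

Let $F(s)=s-s(s-1)/(2B)$. Direct expansion gives
\[
g-\frac GB=F(G+g)-F(G)+\frac1B\int_{G+1}^{G+g}\bigl(s-\tfrac12\bigr)\,ds .
\]
The function $F$ is concave, and $F(B)=F(B+1)=(B+1)/2$. So $F(G_{J'})\ge(B+1)/2$. With $\Omega=\bigcup_{j\le J'}[G_{j-1}+1,G_j]\subseteq[1,\infty)$, summing gives
\[
\sum_jb_j\ge\frac{A(B+1)}2+\frac AB\int_\Omega\bigl(s-\tfrac12\bigr)\,ds .
\]
Since $J\ge1$, this proves the bound when the maximum is zero.

Next, $J'=G_{J'}-|\Omega|$, and either $G_{J'}=B+1$ or $J>J'$. In both cases $J\ge B+1-|\Omega|$. The remaining bound follows from
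\[
\int_\Omega\Bigl(1-\frac AB\bigl(s-\tfrac12\bigr)\Bigr)ds\le\int_0^{B/A}\Bigl(1-\frac AB\,u\Bigr)du=\frac B{2A}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adm}]
In cases (A) and (B), Eq.~\eqref{eq:line} reads $1/A+1/B<2/\kappa$, with $\kappa=k-1$ and $\kappa=8/5$ respectively. By symmetry, assume $A\le B$. Then $B>\kappa$, $AB>\kappa^2$, $A+B>2\kappa$ and $B/A<2B/\kappa-1$. Hence
\[
\Phi(A,B)\ge\frac{AB}2+\frac{A+B}2+\frac B2-\frac B{2A}+\ceil B+3
>\frac{\kappa^2}2+\kappa+B\Bigl(\frac12-\frac1\kappa\Bigr)+\ceil B+\frac72 .
\]
In case (A), $\kappa\ge2$ is an integer, so $\ceil B\ge\kappa+1$. The right side is at least $(\kappa^2+5\kappa+7)/2$, which exceeds $\binom{k+2}2=(\kappa^2+5\kappa+6)/2$.

In case (B), the right side is $6.38+\ceil B-B/8\ge6.38+\frac78\ceil B>8$.

In case (C), write $b=1/(1+u)$ with $u=\sqrt{2\sigma/d}$. Eq.~\eqref{eq:line} and the inequality of arithmetic and geometric means give
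\[
AB>\frac{4b\sigma}{(1-b)^2}=\frac{4\sigma(1+u)}{u^2}\ge2d .
\]
So $\Phi(A,B)>AB/2+4>D$.
\end{proof}

\end{document}
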